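# The sharp Weyl law on noncommutative tori, with Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fathizadeh and Khalkhali proved that the counting function of the conformally perturbed Laplacian on the noncommutative two-torus satisfies $N(E)\sim cE$. We prove that $N(E)=cE+O(E^{1/2})$, and that this remainder is optimal for every deformation parameter and every conformal class. More generally, we prove the Avakumović–Levitan–Hörmander remainder estimate for elliptic systems on noncommutative tori of any dimension, assuming only Lipschitz coefficients. For pseudodifferential operators we prove a sharp local Weyl law and a version of Connes' trace theorem with a power-saving remainder.

## 1. Introduction

Let $d\ge2$. Let $A_\theta$ be the $C^*$-algebra of a noncommutative $d$-torus, with arbitrary $\theta$, unitary monomials $U^n$ ($n\in\mathbb Z^d$) and canonical trace $\mathfrak t$. Fix $r\geq1$. The algebra $\mathcal A=M_r(A_\theta)$ acts by left multiplication on $\mathcal H=L^2(A_\theta,\mathfrak t)^r$, which has the orthonormal basis $U^ne_i$, $1\le i\le r$. For $a\in\mathcal A$ put $\mathfrak t(a)=\sum_i\langle ae_i,e_i\rangle$. Define
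$$D_jU^ne_i=n_jU^ne_i,\qquad \delta_ja=[D_j,a],\qquad a^{(t)}=e^{it\cdot D}ae^{-it\cdot D}\quad(t\in\mathbb R^d).$$
We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and $H^s$ for the Sobolev spaces defined by $\langle D\rangle^s$.

### 1.1. Previous results

Let $d=2$, $r=1$, $\Im\tau>0$ and $\triangle=D_1^2+2\Re(\tau)D_1D_2+|\tau|^2D_2^2$. Let $k\in A_\theta$ be smooth, positive and invertible. The perturbed Laplacian of Fathizadeh and Khalkhali [4] has the same eigenvalues as $k\triangle k$. They proved that its counting function satisfies
$$N(E)=\frac{\pi}{\Im\tau}\,\mathfrak t(k^{-2})\,E+o(E). \tag{1}$$
They also proved Connes' trace theorem for operators of order $-2$.

These results have been extended considerably.

- Ha and Ponge [6] proved Weyl's law for Laplace–Beltrami operators in all dimensions.
- McDonald, Sukochev and Zanin [10] and Ponge [17] extended the trace theorem.
- Eigenvalue asymptotics for operators of negative order and semiclassical Weyl laws were proved in [11, 18, 19, 20]. Operator-valued symbols were treated in [12].
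- Liu and Zhang [9] reached the endpoint class of $L\log L$ potentials.

These Weyl laws determine the leading term. To my knowledge, the sharp remainder was not known for curved irrational noncommutative tori, even in the smooth setting of (1).

On closed manifolds, the sharp remainder is $O(\lambda^{d-1})$, where $\lambda$ is the frequency. For smooth coefficients this is due to Levitan, Avakumović and Hörmander [7], and for general systems to Ivrii (see [8]). Bronstein and Ivrii [2] obtained it when the first derivatives of the coefficients have modulus of continuity $O(1/|\log t|)$. For Hölder exponent $s\le1$, Zielinski [21] obtained $O(\lambda^{d-s'})$ for every $s'<s$; see also [14]. At $s'=s$, the method of [2] loses a logarithmic factor.

### 1.2. New results

Let $\ell\geq1$, and consider the Hermitian form
$$q(u,v)=\sum_{|\alpha|,|\beta|\le\ell}\langle a_{\alpha\beta}D^\beta u,D^\alpha v\rangle,\qquad u,v\in H^\ell,$$
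where the $a_{\alpha\beta}=a_{\beta\alpha}^*$ are bounded operators of norm at most $K$. Assume that the top coefficients, those with $|\alpha|=|\beta|=\ell$, lie in $\mathcal A$ and form a matrix $\geq K^{-1}$. Let $\nu\in\mathcal A$ satisfy $K^{-1}\le\nu\le K$. Put
$$p(\xi)=\sum_{|\alpha|=|\beta|=\ell}\nu^{-1/2}a_{\alpha\beta}\nu^{-1/2}\,\xi^{\alpha+\beta},\qquad \omega(h)=\max_a\sup_{|t|\le h}\|a^{(t)}-a\|,$$
where $a$ ranges over $\nu$ and the top coefficients. Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of the problem $q(u,\cdot)=\mu\langle\nu u,\cdot\rangle$.

**Theorem A.** *There is a constant $C=C(d,\ell,r,K)$ such that, for all $\lambda\geq1$,*
$$\Big|\#\{j:\mu_j\le\lambda^{2\ell}\}-\frac{\lambda^d}{d}\int_{S^{d-1}}\mathfrak t\big(p(\xi)^{-d/2\ell}\big)\,d\xi\Big|\le C\lambda^d\big(\lambda^{-1}+\omega(\lambda^{-1})\big).$$
*In particular, the remainder is $O(\lambda^{d-1})$ for Lipschitz coefficients, and $O(\lambda^{d-s})$ for Hölder coefficients of exponent $s\in(0,1)$.*

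The Laplace–Beltrami operators of [6] are the case $\ell=r=1$, $a_{ij}=\nu^{1/2}g^{ij}\nu^{1/2}$. The Lipschitz and endpoint Hölder estimates appear to be new even for $\theta=0$.

**Theorem B.** *In the setting of (1), if $k$ is smooth or merely Lipschitz, then*
$$N(E)=\frac{\pi}{\Im\tau}\,\mathfrak t(k^{-2})\,E+O(E^{1/2}).$$
*For every $\theta$ and every $\tau$, there is a smooth $k$ for which the remainder is not $o(E^{1/2})$.*

For Lipschitz $k$, the operator $k\triangle k$ is defined by its quadratic form.

Let $\Psi^a$ be the space of classical pseudodifferential operators of real order $a$ on $\mathcal H$ [3, 5]. Write $T^\circ$ for the principal symbol of $T$. For $T\in\Psi^{-d}$, put $\operatorname{res}T=\int_{S^{d-1}}\mathfrak t(T^\circ)$. Call an operator *positively elliptic* if it is symmetric and its principal symbol is positive and invertible for $\xi\neq0$.

**Theorem C.** *Let $A\in\Psi^w$, $w>0$, be positively elliptic, with eigenvalues $\mu_1\le\mu_2\le\cdots$ and an orthonormal eigenbasis $(\varphi_j)$. Let $T\in\Psi^a$.*

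1. *If $a>1-d$, then*
$$\sum_{\mu_j\le\lambda^w}\langle T\varphi_j,\varphi_j\rangle=\frac{\lambda^{d+a}}{d+a}\int_{S^{d-1}}\mathfrak t\big(T^\circ(A^\circ)^{-(d+a)/w}\big)+O(\lambda^{d+a-1}).$$

2. *If $a=-d$, there is a constant $c_{T,A}$ such that*
$$\sum_{j\le n}\langle T\varphi_j,\varphi_j\rangle=\frac{\operatorname{res}T}{d}\log n+c_{T,A}+O(n^{-1/d}).$$

3. *If $T\in\Psi^{-d}$ is positively elliptic, its $n$-th largest positive eigenvalue is*
$$\frac{\operatorname{res}T}{d\,n}+O(n^{-1-1/d}).$$

Positively elliptic operators span $\Psi^{-d}$, so part 3 implies the trace theorem of [4]. Part 1 is optimal in every dimension. Indeed, if $A$ is a Fourier multiplier whose symbol equals $\xi_1$ at large frequencies in a cone around the positive first axis, then each large integer $n$ is an eigenvalue of multiplicity $\gtrsim n^{d-1}$.

### 1.3. Method

The principal symbols are operator valued and may have continuous spectrum, so there is no geodesic flow on which to base a wave parametrix. We instead average the trace of the resolvent over flat connections. Euler's identity for homogeneous functions then becomes an approximate differential equation in the spectral parameter. We apply the identity twice. The second time, we order the factors so that no coefficient is differentiated twice. This is why Lipschitz regularity suffices.

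Several ingredients are classical. The averaging is that of Floquet–Bloch theory. The resolvent approach to remainders goes back to Agmon [1] and Métivier [13], and we use Pleijel's contour argument [16]. Mollification followed by min–max is used as in [2, 21]. The role of the radial direction and of a differential inequality for the resolvent is related to Ivrii's microhyperbolicity [8] and to Mourre's method [15].

## 2. Almost homogeneous families

Let $0<h\le\varepsilon\le1$. In Sections 2 and 3, constants depend only on $d$, $r$, the orders and the constants in the hypotheses. They never depend on $h$, $\varepsilon$ or $\theta$.

For $\eta\in\mathbb R^d$ put
$$X_j=h(D_j+\eta_j),\qquad \Lambda=\langle X\rangle,\qquad \partial_j=h^{-1}\frac{\partial}{\partial\eta_j}.$$
Let $W_n$ be right multiplication by $U^n$. It is unitary, commutes with $\mathcal A$, and satisfies $W_n^*D_jW_n=D_j+n_j$.

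A *family of order $a$* is a map $\eta\mapsto T(\eta)$ that is smooth with values in $\mathcal B(H^s,H^{s-a})$ for every $s$, and satisfies
$$T(\eta+n)=W_n^*T(\eta)W_n\qquad(n\in\mathbb Z^d).$$
We write $T=O_a(\kappa)$ if $\|\Lambda^{s-a}T\Lambda^{-s}\|\le C_s\kappa$ for all $s$ and $\eta$. Thus $O_a(\kappa)O_b(\kappa')=O_{a+b}(\kappa\kappa')$.

For $a>d$ we have $h^d\operatorname{Tr}\Lambda^{-a}\le C$. So a family of order $<-d$ is trace class, and its trace is smooth and $\mathbb Z^d$-periodic in $\eta$. The trace is cyclic on products of total order $<-d$. Define
$$\mathcal T(T)=h^d\int_{[0,1]^d}\operatorname{Tr}T(\eta)\,d\eta,\qquad \mathcal ET=\sum_jX_j\,\partial_jT .$$
Periodicity gives $\mathcal T(\partial_j(X_jT))=0$. Hence
$$\mathcal T(\mathcal ET)=-d\,\mathcal T(T)\qquad\text{if $T$ has order }<-d-1. \tag{2}$$
Moving $X_j$ to the right until it reaches the differentiated factor gives
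$$\mathcal E(S_1\cdots S_n)=\sum_{i}S_1\cdots(\mathcal ES_i)\cdots S_n+\sum_{i<i'}\sum_jS_1\cdots[X_j,S_i]\cdots(\partial_jS_{i'})\cdots S_n. \tag{3}$$
**In (3), no commutator falls on the last factor $S_n$.**

**Definition.** A family $T$ of order $a$ is *almost homogeneous of degree $a$* if, for all $|\alpha|\le2$ and all multi-indices $\gamma\ne0$,
$$\partial^\alpha T=O_{a-|\alpha|}(1),\qquad (\operatorname{ad}X)^\gamma\partial^\alpha T=O_{a-|\alpha|}(\varepsilon),\qquad Q_T:=\mathcal ET-aT=O_a(\varepsilon).$$

Repeated commutators are only required to be $O(\varepsilon)$, not $O(\varepsilon^{|\gamma|})$. The families $1$ and $X_j$ are almost homogeneous, of degrees $0$ and $1$. By Leibniz' rule and (3), a product of almost homogeneous families is almost homogeneous, and the degrees add.

**Lemma 1.** *Let $P$ be symmetric and almost homogeneous of degree $m>0$. Suppose that, for some $c_0\in(0,1]$,*
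$$P+1\ge c_0\Lambda^m. \tag{4}$$
*Then $P(\eta)$ is selfadjoint on $H^m$ and has compact resolvent. For each fixed $z\notin[c_0-1,\infty)$, the resolvent is a family of order $-m$, and $(P-z)^{-1}=O_{-m}(1)$.*

*Proof.* Give $H^s$ the norm $\|\Lambda^s\cdot\|$. By Lax–Milgram, $P+1:H^{m/2}\to H^{-m/2}$ has a uniformly bounded inverse $R_0$.

The derivatives of $t\mapsto e^{it\cdot X}Pe^{-it\cdot X}$ are conjugates of the operators $i^{|\gamma|}(\operatorname{ad}X)^\gamma P$. So this map is smooth into $\mathcal B(H^{m/2},H^{-m/2})$, with uniformly bounded derivatives. Taking inverses, the same holds for $e^{it\cdot X}R_0e^{-it\cdot X}$ in $\mathcal B(H^{-m/2},H^{m/2})$. Differentiating
$$e^{it\cdot X}R_0u=(e^{it\cdot X}R_0e^{-it\cdot X})\,e^{it\cdot X}u$$
shows that $R_0:H^{n-m/2}\to H^{n+m/2}$ is uniformly bounded for each integer $n\geq0$. Duality and interpolation give $R_0=O_{-m}(1)$. This implies selfadjointness and compactness of the resolvent.

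For other $z$, use
$$(P-z)^{-1}=\sum_{j=0}^{2n-1}(z+1)^jR_0^{j+1}+(z+1)^{2n}R_0^n(P-z)^{-1}R_0^n$$
with $n$ large. Smoothness in $\eta$ follows because inversion is smooth. ∎

## 3. The spectral estimate

**Proposition 2.** *Let $P$ be as in Lemma 1, and let $B$ be almost homogeneous of degree $b\geq0$. Assume $m>d+b+1$, and put $\sigma=(d+b)/m$. If $\varepsilon$ is small enough, then*
$$h^d\operatorname{Tr}\big(B(0)\mathbf 1_{(-\infty,1]}(P(0))\big)=\frac{\sin\pi\sigma}{\pi\sigma}\,\mathcal T\big(B(P+1)^{-1}\big)+O(\varepsilon).$$

*Proof.* Let $z\ne1$ lie on the boundary of the square with vertices $\pm1\pm i$. Put $y=|\Im z|$ on the right side of the square, and $y=1$ on the other three sides. Write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms, and set
$$R=(P-z)^{-1},\qquad g_B(\eta,z)=h^d\operatorname{Tr}(BR),\qquad M(\eta,z)=1+h^d\|R\|_2^2.$$
Let $G_B(z)$ and $\overline M(z)$ be the means of $g_B$ and $M$ over $\eta\in[0,1]^d$. The functions $g_1,G_1$ correspond to $B=1$.

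We have $\|R\|\le C/y$. Where $y=1$, (4) gives $|g_1|+M\le C$. On the right side of the square, $h^d\|R\|_2^2=\Im g_1/\Im z$. Hence
$$M\le Cy^{-1}(1+|g_1|),\qquad \overline M\le Cy^{-1}(1+|G_1|). \tag{5}$$

**Step 1: products of resolvents.** Suppose that $T_i=O_m(\kappa_i)$ for $1\le i\le n$, and that at least one $T_i$ is $O_b(\kappa_i)$. We claim that
$$h^d\,|\operatorname{Tr}(RT_1RT_2\cdots RT_n)|\le C\kappa_1\cdots\kappa_n\;y^{-\max(n-2,0)}\,M. \tag{6}$$

We may take all $\kappa_i=1$. By (4), $J=\Lambda^{m/2}(P+1)^{-1/2}$ is uniformly bounded, and
$$\Lambda^{m/2}R\Lambda^{m/2}=J\big(1+(z+1)R\big)J^*.$$
The operators $\widetilde T_i=J^*\Lambda^{-m/2}T_i\Lambda^{-m/2}J$ are uniformly bounded. Since $m-b>d$, one of them satisfies $\|\widetilde T_i\|_1\le Ch^{-d}$, and therefore $\|\widetilde T_i\|_2\le Ch^{-d/2}$.

The trace in (6) equals $\operatorname{Tr}\prod_i\big(1+(z+1)R\big)\widetilde T_i$. Expand this product.

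- The term with no factor $R$ is $O(h^{-d})$.
- A term with one factor $R$ is $O(h^{-d/2}\|R\|_2)$.
- A term with $j\geq2$ factors $R$ is $O(\|R\|_2^2\,\|R\|^{j-2})$.

This proves (6).

**Step 2: a differential equation.** We sum over repeated indices $j,k$. Put
$$V_k=\partial_kP=O_{m-1}(1),\qquad F_k=[X_k,P]=O_m(\varepsilon),\qquad \mathcal L=\mathcal E+mz\frac{\partial}{\partial z}.$$
Formula (3) also holds with $\mathcal L$ in place of $\mathcal E$. We have $\partial_kR=-RV_kR$ and $[X_k,R]=-RF_kR$. Therefore
$$\mathcal ER=-X_kRV_kR=-R(mP+Q_P)R+RF_kRV_kR.$$
Since $RPR=R+zR^2$ and $\partial R/\partial z=R^2$, this reads
$$\mathcal LR=-mR-RQ_PR+RF_kRV_kR. \tag{7}$$
By (3),
$$\mathcal L(BR)=(bB+Q_B)R+B\,\mathcal LR-[X_k,B]RV_kR.$$
Apply $\mathcal T$ and use (2), (7) and cyclicity. We obtain
$$mzG_B'+m(1-\sigma)G_B=Y_B+Z_B, \tag{8}$$
where
$$Y_B=\mathcal T\big(Q_BR-BRQ_PR-[X_k,B]RV_kR\big),\qquad Z_B=\mathcal T(RV_kRBRF_k).$$
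By (6),
$$|Y_B|\le C\varepsilon\overline M,\qquad |Z_B|\le C\varepsilon y^{-1}\overline M. \tag{9}$$

First take $B=1$ and $b=0$. Then (5), (8) and (9) give
$$|G_1'|\le C(1+\varepsilon y^{-2})(1+|G_1|).$$
Apply Gronwall's inequality along the right side of the square, starting from the corners $1\pm i$. Since $\int_\varepsilon^1(1+\varepsilon y^{-2})\,dy\le2$, we get
$$|G_1|\le C,\qquad \overline M\le C/y\qquad(y\geq\varepsilon). \tag{10}$$

**Step 3: a better bound for $Z_B$.** Return to general $B$, and let $y\geq\varepsilon$. By (2),
$$mzZ_B'-dZ_B=\mathcal T\big(\mathcal L(RV_kRBRF_k)\big).$$
Expand the right side by (3), with $F_k$ as the last factor. Every term has the form required in (6), because the factor coming from $B$ has order at most $b$. There are three kinds of terms.

- *$\mathcal L$ falls on $V_k$, $B$ or $F_k$.* We have $\mathcal EV_k=O_m(1)$, $\mathcal EB=O_b(1)$ and $\mathcal EF_k=X_j[X_k,V_j]=O_m(\varepsilon)$. These terms have three resolvents and one factor of size $\varepsilon$.

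- *$\mathcal L$ falls on a resolvent.* By (7), we get one term with three resolvents and one factor of size $\varepsilon$. The other terms have at most five resolvents and two factors of size $\varepsilon$.

- *One factor is commuted with $X_j$, and a later factor is differentiated by $\partial_j$.* The commutator is $-RF_jR$, $[X_j,V_k]$ or $[X_j,B]$, so it supplies a factor of size $\varepsilon$. The last factor is $F_k$ or $\partial_jF_k$, and it supplies a second one. There are at most five resolvents.

By (6), (9) and (10),
$$|Z_B'|\le C(\varepsilon y^{-2}+\varepsilon^2y^{-4}).$$
Where $y=1$ we have $Z_B=O(\varepsilon)$. Integrating from the corners, and using (9) and (10) for $Y_B$, gives
$$|Y_B|+|Z_B|\le C(\varepsilon y^{-1}+\varepsilon^2y^{-3}).$$

Use the principal branch for powers of $-z$. By (8), the derivative of $(-z)^{1-\sigma}G_B(z)$ is $(-z)^{1-\sigma}(Y_B+Z_B)/(mz)$. Integrating along the square from $z=-1$, we obtain
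$$G_B(z)=G_B(-1)(-z)^{\sigma-1}+O\big(\varepsilon\log(2/y)+\varepsilon^2y^{-2}\big)\qquad(y\geq\varepsilon). \tag{11}$$
Also $|G_B(-1)|\le C$ by (6).

**Step 4: removing the average.** The family $\partial_j\partial_k(BR)$ is a sum of products with at most three resolvents. By (6),
$$|\nabla_\eta^2g_B|\le Ch^2y^{-1}M.$$
A smooth $\mathbb Z^d$-periodic function $f$ differs from its mean by at most $C\sup|\nabla^2f|$, because $\nabla f$ has mean zero. Using (5) and $h\le\varepsilon$, we get
$$\sup_\eta|g_B-G_B|\le C\varepsilon^2y^{-2}\big(1+\sup_\eta|g_1|\big). \tag{12}$$

Put $y_0=C_0\varepsilon$. Choose $C_0\geq1$ so large that, for $B=1$ and $y\geq y_0$, the coefficient $C\varepsilon^2y^{-2}$ in (12) is at most $1/2$. Assume that $\varepsilon$ is so small that $y_0<1$.

The quantity $\sup_\eta|g_1|$ is finite, so (10) and (12) give $\sup_\eta|g_1|\le C$ for $y\geq y_0$. In this range, (5), (11) and (12) now give $M\le C/y$ and
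$$g_B(0,z)=G_B(-1)(-z)^{\sigma-1}+O\big(\varepsilon\log(2/y)+\varepsilon^2y^{-2}\big). \tag{13}$$

**Step 5: Pleijel's argument.** Put $z_\pm=1\pm iy_0$. Let $\Gamma$ be the part of the square that runs counterclockwise from $z_+$ to $z_-$. For real $\mu>-1$,
$$\mathbf 1_{\mu\le1}=\frac1{2\pi i}\int_\Gamma\frac{dz}{z-\mu}+\frac{y_0}{2\pi}\sum_\pm\frac1{z_\pm-\mu}+O\Big(\frac{y_0^2}{|z_+-\mu|^2}\Big). \tag{14}$$
To see this, let $v=(1-\mu)/y_0\neq0$. The segment missing from $\Gamma$ contributes $\pi^{-1}\arctan(1/v)$ to Cauchy's integral. The second term in (14) equals $\pi^{-1}v/(1+v^2)$. These differ by $O((1+v^2)^{-1})$. For $v=0$, the first two terms are $1/2$ and $0$, so (14) again holds.

Let $(\psi_j)$ be an orthonormal eigenbasis of $P(0)$, with eigenvalues $x_j$. Put $w_j=h^d\langle B(0)\psi_j,\psi_j\rangle$. The operator norm and trace norm bounds of Step 1, applied to $(P+1)^{-1/2}B(P+1)^{-1/2}$, give
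$$|w_j|\le Ch^d(1+x_j),\qquad \sum_j\frac{|w_j|}{1+x_j}\le C.$$
Take $\mu=x_j$ in (14), multiply by $w_j$, and sum over $j$.

Treating $x_j\le2$ and $x_j>2$ separately, we see that the errors add up to at most $Cy_0^2M(0,z_+)=O(\varepsilon)$. The second terms add up to $-\frac{y_0}{2\pi}\sum_\pm g_B(0,z_\pm)$, which is $O(\varepsilon)$ by (13). Hence
$$\sum_{x_j\le1}w_j=-\frac1{2\pi i}\int_\Gamma g_B(0,z)\,dz+O(\varepsilon).$$
The error in (13) has integral $O(\varepsilon)$ over $\Gamma$. Finally,
$$-\frac1{2\pi i}\int_\Gamma(-z)^{\sigma-1}dz=\frac{(-z_-)^\sigma-(-z_+)^\sigma}{2\pi i\sigma}=\frac{\sin\pi\sigma}{\pi\sigma}+O(\varepsilon).\qquad∎$$

It remains to compute the main term.

**Proposition 3.** *In the setting of Proposition 2, let $P^\circ,B^\circ:\mathbb R^d\to\mathcal A$ be continuous, take smooth elements as values, and be positively homogeneous of degrees $m$ and $b$. Assume $P^\circ(\xi)\geq c|\xi|^m$ with $c>0$. Put $\xi=h\eta$ and $u_i=(P^\circ(\xi)+1)^{-1}e_i$. Suppose that, for all $\eta\in\mathbb R^d$ and all $i$,*
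$$\|(P(\eta)-P^\circ(\xi))u_i\|\le C\varepsilon,\qquad \|(B(\eta)-B^\circ(\xi))u_i\|\le C\varepsilon\langle\xi\rangle^{b-m}. \tag{15}$$
*Then*
$$h^d\operatorname{Tr}\big(B(0)\mathbf 1_{(-\infty,1]}(P(0))\big)=\frac1{d+b}\int_{S^{d-1}}\mathfrak t\big(B^\circ(P^\circ)^{-\sigma}\big)+O(\varepsilon).$$

*Proof.* Let $R_0=(P+1)^{-1}$. Computing the trace in the basis $W_ne_i$ and using the covariance of families gives
$$\mathcal T(BR_0)=\sum_i\int_{\mathbb R^d}\langle (BR_0)(\xi/h)\,e_i,e_i\rangle\,d\xi.$$
We have $R_0e_i=u_i-R_0(P-P^\circ)u_i$. Since $BR_0=O_{b-m}(1)$ and $\Lambda e_i=\langle\xi\rangle e_i$, we also have
$$|\langle BR_0v,e_i\rangle|\le C\langle\xi\rangle^{b-m}\|v\|\qquad(v\in\mathcal H).$$
The function $\langle\xi\rangle^{b-m}$ is integrable, so (15) yields
$$\mathcal T(BR_0)=\int_{\mathbb R^d}\mathfrak t\big(B^\circ(P^\circ+1)^{-1}\big)\,d\xi+O(\varepsilon).$$
Now use polar coordinates and the identity
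$$\int_0^\infty t^{d+b-1}(t^mx+1)^{-1}dt=\frac{\pi}{m\sin\pi\sigma}\,x^{-\sigma},$$
which holds for positive invertible $x$ by the functional calculus. Proposition 2 completes the proof. ∎

## 4. Proof of Theorem A

Put $h=1/\lambda$ and $\varepsilon=h+\omega(h)$. We have $q(u,u)\geq c\|u\|_{H^\ell}^2-C\|u\|^2$, so the counting function is $O(\lambda^d)$ by min–max. We may therefore assume that $\varepsilon$ is small.

**Mollification.** Call a smooth element $a\in\mathcal A$ *slow* if $\|a\|\le C$ and $\|(h\delta)^\gamma a\|\le C_\gamma\varepsilon$ for all $\gamma\ne0$. A slow element, viewed as a constant family, is almost homogeneous of degree $0$. The required Sobolev bounds follow from Leibniz' rule for nonnegative integer indices, and then by duality and interpolation.

Fix a smooth $\phi\geq0$ with integral $1$, supported in the unit ball. For $a=\nu$ or a top coefficient, put $\tilde a=\int\phi(t)a^{(ht)}dt$. Then $\|\tilde a-a\|\le\varepsilon$. For $\gamma\neq0$,
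$$\|(h\delta)^\gamma\tilde a\|=\Big\|\int(\partial_t^\gamma\phi)(t)\,(a^{(ht)}-a)\,dt\Big\|\le C_\gamma\varepsilon.$$
So $\tilde a$ is slow. The bounds involving $K$ are preserved. By the Cauchy integral formula, $f=\tilde\nu^{-1/2}$ and $f^{-1}$ are slow too.

Thus
$$L=\sum_{|\alpha|=|\beta|=\ell}fX^\alpha\tilde a_{\alpha\beta}X^\beta f$$
is nonnegative and almost homogeneous of degree $2\ell$. It satisfies (4), because
$$\langle(L+1)u,u\rangle\geq c\|\Lambda^\ell fu\|^2\geq c'\|\Lambda^\ell u\|^2.$$
Let $n(t)$ be the number of eigenvalues of $L(0)$ that are at most $t$. Define $\tilde p$ as we defined $p$, using the mollified coefficients.

**Counting the mollified eigenvalues.** Fix an integer $k_0$ with $m=2\ell k_0>d+1$. For $t\in[1/2,2]$ put
$$P=(L/t)^{k_0},\qquad P^\circ=(\tilde p/t)^{k_0},\qquad B=B^\circ=1.$$
Then $P$ is nonnegative and almost homogeneous of degree $m$. By Lemma 1,
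$$(P+1)^{-1}=\prod_{\zeta^{k_0}=-1}(L/t-\zeta)^{-1}=O_{-m}(1).$$
Hence $P$ satisfies (4).

To check (15), commute all coefficients to the left. This gives
$$P=\sum_{|\gamma|=m}c_\gamma X^\gamma+O_m(\varepsilon),\qquad P^\circ(\xi)=\sum_{|\gamma|=m}c_\gamma\xi^\gamma,$$
with slow $c_\gamma$. Differentiating $(P^\circ(\xi)+1)^{-1}$ and using $D_je_i=0$, we find
$$\|u_i\|\le C\langle\xi\rangle^{-m},\qquad \|(hD)^\gamma u_i\|\le C_\gamma\varepsilon\langle\xi\rangle^{-m}\quad(\gamma\ne0).$$
Since $X=\xi+hD$, it follows that $\|(X^\gamma-\xi^\gamma)u_i\|\le C\varepsilon$ for $|\gamma|\le m$, and that $\|\Lambda^mu_i\|\le C$. This proves (15).

On the unit sphere, $\|\tilde p^{-d/2\ell}-p^{-d/2\ell}\|\le C\varepsilon$ by the Cauchy integral formula. So Proposition 3 gives, uniformly for $t\in[1/2,2]$,
$$h^dn(t)=\frac{t^{d/2\ell}}d\int_{S^{d-1}}\mathfrak t(p^{-d/2\ell})+O(\varepsilon). \tag{16}$$

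**Comparison.** Take $\eta=0$, and put
$$\tilde q[u]=\sum_{|\alpha|=|\beta|=\ell}\langle\tilde a_{\alpha\beta}X^\beta u,X^\alpha u\rangle.$$
Each lower order term of $h^{2\ell}q(u,u)$ is $O(h\|\Lambda^\ell u\|^2)$. Hence, with $\kappa=C_1\varepsilon$ for a suitable constant $C_1$,
$$\Big|\big(h^{2\ell}q(u,u)-\langle\nu u,u\rangle\big)-\big(\tilde q[u]-\langle\tilde\nu u,u\rangle\big)\Big|\le C\varepsilon\|\Lambda^\ell u\|^2\le\kappa\big(\tilde q[u]+\langle\tilde\nu u,u\rangle\big).$$
The eigenvalues of $\tilde q$ relative to $\tilde\nu$ are those of $L(0)$. By min–max,
$$n\Big(\frac{1-\kappa}{1+\kappa}\Big)\le\#\{j:\mu_j\le\lambda^{2\ell}\}\le n\Big(\frac{1+\kappa}{1-\kappa}\Big).$$
Together with (16), this proves Theorem A. ∎

## 5. Proof of Theorem B

The eigenvalues of $k\triangle k$ are those of the problem $\triangle u=\mu k^{-2}u$. Apply Theorem A with $\ell=1$, $\nu=k^{-2}$ and $p(\xi)=k^2|\xi_1+\tau\xi_2|^2$. Since
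$$\frac12\int_{S^1}|\xi_1+\tau\xi_2|^{-2}\,d\xi=\frac{\pi}{\Im\tau},$$
this gives the remainder estimate.

For optimality, we put a band of the round sphere into the metric. Write $\tau=\tau_1+i\tau_2$, and let $U,V$ be the generators of $A_\theta$. Choose a smooth positive function $\kappa$ on the unit circle with
$$\kappa(e^{ix})=\tau_2^{-1}\cosh(\tau_2x)\qquad(|x|\le3),$$
and let $k=\kappa(U)$.

For $n\in\mathbb Z$, let $\mathcal H_n$ be the closed span of $\{U^jV^n:j\in\mathbb Z\}$. These mutually orthogonal spaces reduce $k\triangle k$. Identify $\mathcal H_n$ with $L^2(\mathbb R/2\pi\mathbb Z)$ by $U^jV^n\mapsto e^{ijx}$. For every $\theta$, the operator $k\triangle k$ acts on $\mathcal H_n$ as
$$L_n=\kappa\big((-i\partial_x+\tau_1n)^2+\tau_2^2n^2\big)\kappa.$$

Fix $\gamma$ with $\operatorname{sech}\tau_2<\gamma<1$. Let $l$ be a large integer, and let $\gamma l\le n\le l$. Put $u(x)=P_l^n(\tanh\tau_2x)$, where $P_l^n$ is the associated Legendre function. Then $u$ is real and nonzero, and $u$ and $u'$ decay exponentially on $\mathbb R$. Legendre's equation becomes
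$$-u''+Wu=0,\qquad W=\tau_2^2\big(n^2-l(l+1)\operatorname{sech}^2(\tau_2x)\big).$$
By the choice of $\gamma$, we have $W\geq cl^2$ for $|x|\geq1$.

Let $\zeta$ be a smooth real function equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Integration by parts gives
$$\int\big(|(\zeta u)'|^2+W\zeta^2u^2\big)=\int\zeta'^2u^2.$$
Therefore
$$\int_{|x|\geq2}(u'^2+l^2u^2)\le C\int_{\mathbb R}u^2. \tag{17}$$

Choose $\chi\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$. Regard $v=\kappa^{-1}e^{-i\tau_1nx}\chi u$ as a function on the circle. Then
$$\big(L_n-l(l+1)\big)v=-\kappa e^{-i\tau_1nx}(2\chi'u'+\chi''u).$$
By (17), the right side has norm at most $C\|u\|_{L^2(\mathbb R)}$, while $\|v\|\geq c\|u\|_{L^2(\mathbb R)}$ for large $l$. So $L_n$ has an eigenvalue within distance $C$ of $l(l+1)$, with $C$ independent of $l$ and $n$.

It follows that $N$ increases by at least $(1-\gamma)l$ over an interval of bounded length around $l(l+1)$. The main term increases by $O(1)$ there. Consequently,
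$$\limsup_{E\to\infty}E^{-1/2}\Big|N(E)-\frac{\pi}{\Im\tau}\mathfrak t(k^{-2})E\Big|\geq\frac{1-\gamma}2>0.\qquad∎$$

## 6. Proof of Theorem C

We use the following standard facts about the calculus [3, 5]. Classical operators are closed under products and adjoints, and principal symbols respect both operations. An operator with invertible principal symbol has a classical inverse modulo smoothing operators. Smoothing operators belong to every $\Psi^a$.

A symbol $\rho\in S^a$ is a series $\rho(\xi)=\sum_nU^n\rho_n(\xi)$ with matrix-valued $\rho_n$ satisfying
$$|\partial_\xi^\alpha\rho_n(\xi)|\le C_{\alpha,s}\langle n\rangle^{-s}\langle\xi\rangle^{a-|\alpha|}\qquad\text{for all }\alpha,s.$$
Define the family
$$\operatorname{Op}_\eta(\rho)=\sum_nU^n\rho_n(D+\eta).$$
The usual operator with symbol $\rho$ is $\operatorname{Op}_0(\rho)$. We verify the hypotheses of Proposition 3 with $\varepsilon=h$.

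**Almost homogeneity.** We have $\|\Lambda^sU^n\Lambda^{-s}\|\le C_s\langle n\rangle^{|s|}$ and $h\langle D+\eta\rangle\le\Lambda$. Hence $h^a\operatorname{Op}_\eta(\rho)=O_a(1)$ whenever $a\geq0$ and $\rho\in S^a$.

Let $\rho$ be classical of order $a\geq2$, and put $S=h^a\operatorname{Op}_\eta(\rho)$. Then
$$(\operatorname{ad}X)^\gamma\partial^\alpha S=h^{|\gamma|+a-|\alpha|}\operatorname{Op}_\eta(\delta^\gamma\partial_\xi^\alpha\rho),$$
$$Q_S=h^a\operatorname{Op}_\eta\Big(\xi\cdot\nabla_\xi\rho-a\rho+\sum_j\delta_j\partial_{\xi_j}\rho\Big).$$
By Euler's identity, the last symbol lies in $S^{a-1}$. So $S$ is almost homogeneous of degree $a$.

**Symmetry and coercivity.** Suppose that $\operatorname{Op}_0(\rho)$ is positively elliptic of order $m\geq2$. For every $\eta$,
$$\operatorname{Op}_\eta(\rho)^*=\operatorname{Op}_\eta(\rho^\star),\qquad \rho^\star(\xi)=\sum_n(U^n)^*\rho_n(\xi-n)^*.$$
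By Taylor's formula, $\rho^\star$ is classical with the same principal part $\rho^\circ$. Replacing $\rho$ by $(\rho+\rho^\star)/2$ leaves $\operatorname{Op}_0(\rho)$ unchanged and makes every $\operatorname{Op}_\eta(\rho)$ symmetric.

Choose $S_0\in\Psi^{m/2}$ with principal symbol $(\rho^\circ)^{1/2}$. Then $\operatorname{Op}_\eta(\rho)-S_0^*S_0$ has order $m-1$, uniformly for $\eta\in[0,1]^d$. A parametrix for $S_0$ and interpolation give
$$\operatorname{Op}_\eta(\rho)\geq c\langle D+\eta\rangle^m-C.$$
By covariance, this holds for all $\eta$. So $P=h^m\operatorname{Op}_\eta(\rho)$ satisfies (4) for small $h$. We take $P^\circ=\rho^\circ$, extended by $0$ at the origin.

**Condition (15).** For all $\gamma$ we have $\|\delta^\gamma(P^\circ(\xi)+1)^{-1}\|\le C_\gamma\langle\xi\rangle^{-m}$. Hence $u_i=\sum_nU^nv_n$, where $v_n\in\mathbb C^r$ and $|v_n|\le C_s\langle n\rangle^{-s}\langle\xi\rangle^{-m}$ for every $s$.

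For any classical symbol $\beta$ of order $a\geq2$, and $\xi=h\eta$,
$$\|h^a\beta(n+\eta)-\beta^\circ(\xi)\|\le Ch^a\langle n\rangle^a\langle\eta\rangle^{a-1}\le Ch\langle n\rangle^a\langle\xi\rangle^{a-1}.$$
Summing over $n$ gives
$$\|(h^a\operatorname{Op}_\eta(\beta)-\beta^\circ(\xi))u_i\|\le Ch\langle\xi\rangle^{a-m}.$$
This gives both inequalities in (15).

**Proof of part 1.** Let $T\in\Psi^a$, where $a$ is now any real number. Choose positive integers $k_1,k_2$ with
$$b=a+k_1w\geq2,\qquad m=k_2w>d+b+1.$$
Apply Proposition 3 with $h=1/\lambda$, $B(0)=h^bTA^{k_1}$ and $P(0)=h^mA^{k_2}$. The operator $A$ is bounded below by the coercivity argument above. So for large $\lambda$, the condition $\mu_j^{k_2}\le\lambda^m$ is equivalent to $\mu_j\le\lambda^w$. We obtain
$$\Sigma(\lambda):=\sum_{\mu_j\le\lambda^w}\mu_j^{k_1}\langle T\varphi_j,\varphi_j\rangle=\frac{I\lambda^{d+b}}{d+b}+e(\lambda),\qquad e(\lambda)=O(\lambda^{d+b-1}),$$
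where $I=\int_{S^{d-1}}\mathfrak t\big(T^\circ(A^\circ)^{-(d+a)/w}\big)$.

Integrating $x^{a-b}\,d\Sigma(x)$ by parts gives
$$\sum_{\mu_j\le\lambda^w}\langle T\varphi_j,\varphi_j\rangle=\mathrm{const}+I\int_1^\lambda x^{d+a-1}dx+\lambda^{a-b}e(\lambda)+(b-a)\int_1^\lambda x^{a-b-1}e(x)\,dx. \tag{18}$$
For $a>1-d$, this proves part 1.

**Proof of part 2.** For $a=-d$, the last integrand in (18) is $O(x^{-2})$. So the right side of (18) is
$$(\operatorname{res}T)\log\lambda+\mathrm{const}+O(\lambda^{-1}).$$
Take $\lambda=\mu_n^{1/w}$. Part 1, applied to the identity operator, shows that $n=c\lambda^d+O(\lambda^{d-1})$ with $c>0$. It also shows that $\mu_n$ has multiplicity $O(\lambda^{d-1})$.

If $\mu_j=\lambda^w$, then $\varphi_j=\lambda^{-m}A^{k_2}\varphi_j$, so $\|\varphi_j\|_{H^{-m}}\le C\lambda^{-m}$. By interpolation,
$$\|T\varphi_j\|\le C\|\varphi_j\|_{H^{-d}}\le C\lambda^{-d}.$$
The sums over $j\le n$ and over $\mu_j\le\lambda^w$ therefore differ by $O(\lambda^{-1})$. Since $\log\lambda=d^{-1}\log(n/c)+O(\lambda^{-1})$, part 2 follows.

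**Proof of part 3.** By ellipticity, $\ker T$ is finite dimensional and consists of smooth vectors. Let $\Pi$ be the orthogonal projection onto it. For every $s$, the map $T+\Pi:H^s\to H^{s+d}$ is Fredholm with trivial kernel and cokernel. Its inverse $A$ differs from a parametrix by a smoothing operator. So $A\in\Psi^d$ is positively elliptic, with $A^\circ=(T^\circ)^{-1}$.

By part 1, $A$ has $d^{-1}(\operatorname{res}T)\lambda^d+O(\lambda^{d-1})$ eigenvalues that are at most $\lambda^d$. Hence its $n$-th eigenvalue is
$$\frac{d\,n}{\operatorname{res}T}+O(n^{1-1/d}).$$
Up to finitely many terms, the positive eigenvalues of $T$ are the reciprocals of those of $A$. This proves part 3. ∎
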